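\documentclass[pra,aps,amssymb,amsmath,12pt]{revtex4}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title{Exact Soliton Masses for Two-Dimensional Wess-Zumino Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Witten-Olive mass formula for the solitons of two-dimensional \(\mathcal{N}=(2,2)\) Wess-Zumino (Landau-Ginzburg) quantum field theories. Let \(W\) be a polynomial superpotential in any number of fields, subject to a growth condition, and fix the field at two vacua \(a\) and \(b\) at the ends of an interval of length \(L\). If the vanishing cycles of \(a\) and \(b\) have nonzero intersection number, the ground state energy converges, as \(L\to\infty\), to the classical value \(2|W(b)-W(a)|\). For \(a=b\) it vanishes exactly. Neither weak coupling nor integrability is assumed. The limit is uniform in the spacing of a supersymmetric lattice and holds also for the continuum Hamiltonian, which we construct.

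The proof combines Ward inequalities that are uniform in both cutoffs with the index of a family of supercharges parametrized by two Lefschetz thimbles. It produces the soliton at any prescribed macroscopic position in the interval.

For a single field it follows that, for every polynomial \(W\), the quantum theory saturates the Bogomolny bound whenever a classical soliton does.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The purpose of this article is to determine, exactly and at arbitrary coupling, the soliton masses of a class of interacting quantum field theories. Witten and Olive \cite{WO} observed in 1978 that topological charges enter the supersymmetry algebra as central terms. They argued that, with extended supersymmetry, the classical mass of a soliton which saturates the Bogomolny bound \cite{Bog} receives no quantum correction. The algebra itself yields only a lower bound, however. That the bound is attained is inferred by following a semi-classical multiplet as the coupling grows, and this presupposes the existence of both the theory and the multiplet. We shall prove the equality for the two-dimensional \(\mathcal{N}=(2,2)\) Wess-Zumino models, where it underlies a large literature \cite{FMVW,CFIV,CV,GMW}. We know of no earlier proof, even at weak coupling.

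Such a model is specified by a polynomial \(W:\mathbb{C}^n\to\mathbb{C}\) of degree \(p\geq2\), whose critical points are called \textit{vacua}. We write \(\partial W\) for its holomorphic gradient and \(u\cdot v=\sum u^iv^i\). A static classical field joining two vacua \(a\) and \(b\) has energy
\begin{equation}\label{eq:classical}
\int\left(|\phi'|^2+|\partial W(\phi)|^2\right)dx\;\geq\;M:=2\,|W(b)-W(a)|,
\end{equation}
with equality precisely when
\begin{equation}\label{eq:bps}
\phi'=\zeta\,\overline{\partial W(\phi)}
\end{equation}
for a constant phase \(\zeta\). Equation (\ref{eq:bps}) is the gradient flow of \(2\re(\bar\zeta W)\), which solves the zero-energy Hamilton-Jacobi equation for the potential \(-|\partial W|^2\). The quantum Hamiltonian is, formally,
\begin{equation}\label{eq:formal}
H=\int_0^L\Big\{|\pi|^2+|\phi'|^2+|\partial W(\phi)|^2+\Big(\psi^{*\prime}\cdot\theta+\sum_{i,j}\overline{\partial_i\partial_jW(\phi)}\,\psi^{i*}\theta^{j*}+\text{h.c.}\Big)\Big\}dx ,
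\end{equation}
where \(\pi\) is conjugate to \(\phi\) and \((\psi,\theta)\) are the components of \(n\) Dirac fields. We impose \(\phi(0)=a\) and \(\phi(L)=b\), and take \(L\geq3\) to be an integer. In Sect.~\ref{sec:lattice} we define a lattice version \(H_{\epsilon,L}(a,b)\) of (\ref{eq:formal}) for each spacing \(\epsilon=1,\frac12,\frac13,\dots\). In the Appendix we show that it converges, in the norm resolvent sense and without counterterms, to a continuum Hamiltonian \(H_{0,L}(a,b)\) with discrete spectrum. By the \textit{soliton mass} we mean the limit, as \(L\to\infty\), of the difference between the ground state energies of \(H_{\epsilon,L}(a,b)\) and \(H_{\epsilon,L}(a,a)\).

We shall require that, for some \(C\) and some \(0<\eta<1\),
\begin{equation}\label{eq:growth}
|z|^\eta+\sum_{|\gamma|\geq2}|\partial^\gamma W(z)|\leq C\left(1+|\partial W(z)|\right)^{1-\eta}\qquad\forall\;z\in\mathbb{C}^n .
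\end{equation}
This is automatic for \(n=1\). It holds whenever the top degree part of \(W\) has an isolated critical point, and for sums of such polynomials in separate variables. It forces the set of vacua to be bounded, hence finite, but it allows degenerate vacua.

We shall also need the classical solitons not to cancel in pairs. Suppose that \(W(a)\neq W(b)\). Choose \(w\in\mathbb{C}\), off the line through these two values, so that every critical value in the closed triangle with vertices \(W(a),W(b),w\) lies on the side \([W(a),W(b)]\). By \textit{thimbles} at \(a\) and \(b\) we mean continuous maps \(u\mapsto a_u\) and \(v\mapsto b_v\), from a closed ball of radius \(\rho>1\) about the origin of \(\mathbb{R}^n\) into \(\mathbb{C}^n\), with \(a_0=a\), \(b_0=b\) and
\begin{equation}\label{eq:thimbles}
W(a_u)=W(a)+|u|\,(w-W(a)),\qquad W(b_v)=W(b)+|v|\,(w-W(b)).
\end{equation}
They can meet only where \(|u|=|v|=1\). The map \((u,v)\mapsto b_v-a_u\) therefore has a degree \(\nu\) on the boundary of the product \(\Delta\) of the two balls. For nondegenerate vacua the standard choice is given by unstable manifolds of the flows (\ref{eq:bps}). Then \(\pm\nu\) is the intersection number of the two vanishing cycles in \(W^{-1}(w)\), which is the \textit{soliton number} of Cecotti and Vafa \cite{CV}.

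Finally, let \(z_I\) denote the mean of \(\phi\) over an interval \(I\), and set
\begin{equation}\label{eq:position}
\mathsf{X}:=\frac1L\sum_I\re\frac{W(z_I)-W(b)}{W(a)-W(b)} ,
\end{equation}
the sum being over the \textit{interior cells} \(I=[j,j+1]\), \(1\leq j\leq L-2\). A classical soliton centered at \(x=rL\) has \(\mathsf{X}\to r\), so that \(\mathsf{X}\) measures position. Our result is the following.

\begin{quote}
\textit{\textbf{Theorem.} Let \(W\) satisfy (\ref{eq:growth}), let \(a\) and \(b\) be vacua, and let \(\epsilon\) range over \(\{0,1,\frac12,\frac13,\dots\}\).}

\textit{(i) For all \(\epsilon\) and \(L\) the lowest eigenvalue of \(H_{\epsilon,L}(a,a)\) is zero, and \(H_{\epsilon,L}(a,b)\geq M\).}

\textit{(ii) Suppose that \(W(a)\neq W(b)\) and that \(\nu\neq0\) for some pair of thimbles. Given \(0<r<1\) and \(\delta>0\), there is an \(L_0\) with the following property. For all \(L\geq L_0\) and all \(\epsilon\), the spectral subspace of \(H_{\epsilon,L}(a,b)\) for \([M,M+\delta]\) contains a unit vector in which \(|\mathsf{X}-r|\leq\delta\) with probability at least \(1-\delta\).}

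\textit{(iii) Under the same hypotheses, for every fixed \(k\), the \(k\)-th eigenvalue \(E_k(\epsilon,L)\) of \(H_{\epsilon,L}(a,b)\) satisfies}
\begin{equation}\label{eq:main}
\lim_{L\to\infty}\;\sup_\epsilon\,\big|E_k(\epsilon,L)-2|W(b)-W(a)|\,\big|=0 .
\end{equation}
\end{quote}
Thus the soliton mass equals \(M\), in whichever order the two cutoffs are removed. Part (ii) shows that this energy belongs to an interface that can be placed anywhere in the bulk, and not merely to a layer attached to one of the walls.

In Sect.~\ref{sec:lattice} we introduce a lattice supercharge whose square is exactly \(W(b)-W(a)\), and prove (i). In Sect.~\ref{sec:estimates} we show, with constants independent of both cutoffs, that long averages of the field in a state of bounded energy concentrate on the vacua. This sharpens the Bogomolny bound when the boundary values are not vacua. In Sect.~\ref{sec:existence} we let the boundary values range over the thimbles. An index equal to \(\pm\nu\) forces a zero mode to occur somewhere in this family, and the sharpened bound drives it to \((a,b)\) as \(L\to\infty\). Examples are given in Sect.~\ref{sec:examples}. The relation to earlier work is easier to explain with the argument in hand, and we take it up in Sect.~\ref{sec:concluding}.

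\section{Supersymmetric Lattice Systems}
\label{sec:lattice}

\subsection{Supercharge Preliminaries}
\label{subsec:supercharge}

Let \(\epsilon>0\) and \(N=L/\epsilon\). The \textit{sites} are the points \(j\epsilon\) and the \textit{links} \(e\) are the intervals between consecutive sites. A configuration is a continuous map \(\phi:[0,L]\to\mathbb{C}^n\), affine on each link, with \(\phi(0)=\alpha\) and \(\phi(L)=\beta\). For the present \(\alpha\) and \(\beta\) are arbitrary. The Hilbert space consists of square integrable functions of the values \(\phi_j=\phi(j\epsilon)\), \(0<j<N\), with values in a finite dimensional Fock space \(\mathcal{F}\). The latter carries \(n\) fermionic annihilation operators \(\psi_j\) for each interior site and \(n\) more, \(\theta_e\), for each link.

For \(G\in L^2([0,L],\mathbb{C}^n)\), with norm \(|G|_2\), we put
\begin{equation}
\theta(G)=\epsilon^{-1/2}\sum_e\theta_e\cdot\!\int_eG,\qquad
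\theta^*(G)=\epsilon^{-1/2}\sum_e\theta^*_e\cdot\!\int_eG,\qquad
\bar\partial=\epsilon^{-1/2}\sum_j\psi_j^*\cdot\frac{\partial}{\partial\bar\phi_j}.
\end{equation}
The first two operators have norm at most \(|G|_2\), and \(\{\theta(G),\theta^*(\tilde G)\}=\int G\cdot\tilde G\) if either function is constant on links. We consider supercharges of the form
\begin{equation}\label{eq:Q}
Q=\bar\partial+\theta^*(\phi')+\theta(F),\qquad H=QQ^*+Q^*Q ,
\end{equation}
where \(F\in L^2\) is a holomorphic polynomial in the \(\phi_j\). The operator \(\bar\partial\) squares to zero and anticommutes with the other two terms, so \(Q^2=\int F\cdot\phi'\). We call \(Q\) \textit{admissible} if, identically in \(\phi\),
\begin{equation}\label{eq:admissible}
Q^2=\int_0^LF\cdot\phi'\,dx=Z:=W(\beta)-W(\alpha).
\end{equation}
The choice \(F=\partial W(\phi)\) is admissible by the chain rule, and it defines \(H_{\epsilon,L}(\alpha,\beta)\). Expanding the anticommutator gives a nearest neighbor discretization of (\ref{eq:formal}). Multiplying \(W\) by a phase changes this Hamiltonian only by a fermion number rotation of \(\mathcal{F}\).

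For admissible \(Q\) and a phase \(\zeta\) let \(D_\zeta=\zeta Q+\bar\zeta Q^*\), and write \(D=D_1\). These are constant coefficient Dirac operators with smooth Hermitian potentials. By Chernoff's theorem \cite{Chernoff} such operators and all their powers are essentially self-adjoint on \(C_c^\infty\). Since
\begin{equation}\label{eq:square}
D_\zeta^2=H+2\re(\zeta^2Z),
\end{equation}
they share a domain, on which \(Q\) and \(Q^*\) are defined, and
\begin{equation}\label{eq:bound}
H\geq2|Z| .
\end{equation}

We need three further facts, in whose proofs the constants may depend on \(\epsilon\) and \(L\). The anticommutator \(\{Q,\theta(\overline{\phi'})\}\) equals \(|\phi'|_2^2\) plus a constant matrix. Taking its expectation gives
\begin{equation}\label{eq:confining}
\big\|\,|\phi'|_2\,\Psi\big\|\leq C\left(\|D\Psi\|+\|\Psi\|\right),
\end{equation}
uniformly for bounded \(\alpha,\beta\) and all admissible \(F\). As \(|\phi'|_2\) grows linearly at infinity, local ellipticity shows that \textit{\(D\) has compact resolvent}.

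Next let \(\Psi\) be an eigenvector and apply (\ref{eq:confining}) to \(\min(1+|\phi'|_2,T)^k\,\Psi\). The commutator of this weight with \(D\) is bounded by a multiple of the weight, uniformly in \(T\). Induction on \(k\) shows that all moments of \(\Psi\) are finite, and the equation then shows that \textit{eigenvectors are Schwartz functions}.

Lastly, \textit{the resolvent is norm continuous} in \(\alpha,\beta\) and the coefficients of \(F\), the degree of \(F\) being bounded. Indeed, let \(\chi\) be a smooth cutoff to \(|\phi'|_2\leq T\), with gradient \(O(1/T)\). Then \((1-\chi)(D\pm i)^{-1}=O(1/T)\) by (\ref{eq:confining}), while for a second operator \(\hat D\)
\begin{equation}
(\hat D-i)^{-1}\chi-\chi(D-i)^{-1}=(\hat D-i)^{-1}(\chi D-\hat D\chi)(D-i)^{-1}.
\end{equation}
The middle factor is \(O(1/T)\) plus the difference of the two potentials on a compact set.

\subsection{Free Fields and the Vacuum Sector}
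\label{subsec:free}

For \(0<k<N\) let \(s_k\) be the piecewise affine interpolant of \(\sqrt{2/L}\sin(\pi kx/L)\). Let \(c_k\) be the step function formed from the values of \(\sqrt{2/L}\cos(\pi kx/L)\) at the midpoints of the links, and let \(c_0=L^{-1/2}\). The \(c_k\) are orthonormal, and \(s_k'=\lambda_kc_k\) with \(\lambda_k=\frac2\epsilon\sin\frac{\pi k}{2N}\). Introduce coordinates \(y_k\in\mathbb{C}^n\) by
\begin{equation}\label{eq:modes}
\phi=\alpha+(\beta-\alpha)\frac xL+\sum_{0<k<N}\lambda_k^{-1/2}y_ks_k ,
\end{equation}
and put \(\hat\theta_k=\epsilon^{-1/2}\sum_e\theta_e\int_ec_k\) and \(\hat\psi_k=\epsilon^{1/2}\sum_js_k(j\epsilon)\psi_j\). Then
\begin{equation}\label{eq:Qmodes}
Q=Q_0+L^{-1/2}\hat\theta_0^*\cdot(\beta-\alpha)+\sum_{0\leq l<N}\hat\theta_l\cdot F_l,\qquad F_l=\int c_lF,
\end{equation}
where \(Q_0=\sum_k\lambda_k^{1/2}\mathsf{q}_k\) and \(\mathsf{q}_k=\hat\psi_k^*\cdot\partial/\partial\bar y_k+\hat\theta_k^*\cdot y_k\). In terms of \(\mathsf{b}_k=(\hat\theta_k+\hat\psi_k)/\sqrt2\) and \(\mathsf{d}^*_k=(\hat\theta_k-\hat\psi_k)/\sqrt2\) one finds
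\begin{equation}\label{eq:number}
\mathsf{N}_k:=\{\mathsf{q}_k,\mathsf{q}_k^*\}=\Big(-\frac{\partial}{\partial y_k}\cdot\frac{\partial}{\partial\bar y_k}+|y_k|^2-n\Big)+\mathsf{b}_k^*\cdot\mathsf{b}_k+\mathsf{d}_k^*\cdot\mathsf{d}_k .
\end{equation}
This is a number operator, whose kernel is spanned by \(e^{-|y_k|^2}\prod_i(\hat\theta_k^{i*}-\hat\psi_k^{i*})|0\rangle\). Thus \(D_0:=Q_0+Q_0^*\) has square \(\sum\lambda_k\mathsf{N}_k\), and its kernel is a copy of the Fock space \(\Lambda\mathbb{C}^n\) of \(\hat\theta_0\).

Now take \(\alpha=\beta=a\), a vacuum, and \(F=\partial W(\phi)\). Then \(\sum_{k\geq1}F_k\cdot y_k=0\), and \(F_0\) vanishes at \(y=0\). By exactness of the Koszul complex, \(F_k=\sum_{l\geq1}K_{kl}y_l\) for \(k\geq1\), with \(K\) a polynomial matrix that is antisymmetric in the combined mode and field indices. We may also write \(F_0=\sum_{l\geq1}K_{0l}y_l\) and extend \(K\) antisymmetrically. The nilpotent matrix \(S=\frac12\sum\hat\theta_k\cdot K_{kl}\hat\theta_l\) satisfies \([S,Q_0]=\theta(F)\) and \([S,\theta(F)]=0\), so that
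\begin{equation}
Q=e^SQ_0e^{-S}.
\end{equation}
For \(0\neq\Omega\in\ker D_0\), the Schwartz function \(\Psi=e^S\Omega\) is therefore annihilated by \(Q\). Its component without \(\psi\)-particles is nonzero at \(y=0\), since this is true of \(\Omega\).

Suppose that \(D\) were invertible, and let \(\Xi=D^{-1}\Psi\), a smooth function. The vector \(Q^*\Xi\) is orthogonal to both \(\Psi\) and \(Q\Xi\), so it vanishes and \(\Psi=Q\Xi\). At \(y=0\), however, \(Q\Xi=\bar\partial\Xi\), and every term of this contains a \(\psi\)-particle. This contradiction shows that \(H_{\epsilon,L}(a,a)\) has a zero mode. Together with (\ref{eq:bound}) it proves part (i) of the Theorem for \(\epsilon>0\).

\section{Uniform Estimates for States of Bounded Energy}
\label{sec:estimates}

We call an admissible supercharge \textit{regular} if two conditions hold. First, \(F=\partial W(\phi)\) on \([1,L-1]\). Second, on each of the \textit{end cells} \([0,1]\) and \([L-1,L]\), \(F\) depends only on the field in that cell, and the integral of \(F\cdot\phi'\) over the cell equals the increment of \(W(\phi)\) across it.

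In this section \(Q\) is regular and \(\mathcal{V}\) is the spectral subspace of \(H\) for \([0,E]\). Constants may depend on \(W\), on \(E\), on a bound for \(|\alpha|+|\beta|\), and on the exponents and auxiliary functions that occur. They never depend on \(\epsilon\) or \(L\).

\subsection{Ward Inequalities and Moments of the Field}
\label{subsec:ward}

Write \(\langle\,\cdot\,\rangle\) for the expectation in a unit vector \(\Psi\in\mathcal{V}\). For a function \(Y\) of the field, let
\begin{equation}
[Y]_q:=\sup_\Psi\,\langle|Y|^q\rangle^{1/q}.
\end{equation}
These norms obey the inequalities of H\"older and Minkowski. They are finite on functions of polynomial growth, because \(\mathcal{V}\) is a finite dimensional space of Schwartz functions. Since \(Q^2\) is a scalar, \(Q\) and \(Q^*\) commute with \(H\), and they act on \(\mathcal{V}\) with norm at most \(\sqrt E\). Hence any matrix valued function \(R\) of polynomial growth, with pointwise norm \(|R|\), satisfies
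\begin{equation}\label{eq:basic}
|\langle\{Q,R\}\rangle|\leq2\sqrt E\,[\,|R|\,]_1 .
\end{equation}

We call a function \(X\) \textit{exact, of size} \(\Gamma=|G|_2+|\tilde G|_2\), if
\begin{equation}
X=\{Q,\theta(G)+\theta^*(\tilde G)\}=\int(G\cdot\phi'+\tilde G\cdot F)\,dx ,
\end{equation}
where \(G\) and \(\tilde G\) are holomorphic polynomials in the field and \(\tilde G\) is constant on links. For a smooth scalar function \(\Phi\), of polynomial growth together with its derivatives, let \(|\bar\partial\Phi|\) be the pointwise norm of \([Q,\Phi]\). The Schwarz inequality gives \(|\bar\partial\Phi|\leq|h|_2\) for \(\Phi=\int h\cdot\bar\phi\), and other cases follow from the chain rule.

Suppose that the pairs \((G_m,\tilde G_m)\) have disjoint supports in \([0,L]\). Applying (\ref{eq:basic}) to \(R=\sum\Phi_m(\theta(G_m)+\theta^*(\tilde G_m))\), we obtain the \textit{Ward inequality}
\begin{equation}\label{eq:ward}
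\Big|\Big\langle\sum_m\Phi_mX_m\Big\rangle\Big|\leq4\sqrt E\,\Big[\Big(\sum_m|\Phi_m|^2\Gamma_m^2\Big)^{1/2}\Big]_1+\sum_m\big[\,|\bar\partial\Phi_m|\,\Gamma_m\big]_1 .
\end{equation}
As a first application let \(X=\int G\cdot\phi'\) with \(G\) independent of the field, and take \(\Phi=|X|^{2q-2}\bar X\) for an integer \(q\geq1\). The quantity \(|\bar\partial\bar X|\) is then a constant, and
\begin{equation}\label{eq:linear}
[X]_{2q}\leq4\sqrt E\,|G|_2+\big(q\,|G|_2\,|\bar\partial\bar X|\big)^{1/2}.
\end{equation}

Let \(B=[2^kj,2^k(j+1)]\subset[0,L]\) be a dyadic interval, with \(k\) of either sign. The means of \(\phi\) over its two halves are \(z_B\pm d_B\), where
\begin{equation}
d_B=\int t_B\,\phi'\,dx=-\int t_B'\,\phi\,dx,\qquad t_B(x)=|B|^{-1}\operatorname{dist}(x,\mathbb{R}\setminus B).
\end{equation}
Since \(|t_B|_2\leq|B|^{1/2}\) and \(|t_B'|_2=|B|^{-1/2}\), inequality (\ref{eq:linear}) gives
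\begin{equation}\label{eq:increments}
[d_B]_q\leq C\qquad\text{for }|B|\leq1 .
\end{equation}

To treat a holomorphic polynomial \(f\) on \(\mathbb{C}^n\), put \(f^{[1]}(z,z')=\int_0^1\partial f(z+s(z'-z))\,ds\). Given \(x\in B\), let \(B=B_0\supset B_1\supset\cdots\) be the successive halves that contain \(x\), ties being broken to the left. Summing the increments of \(f(z_{B_k})\), we get
\begin{equation}\label{eq:telescope}
f(\phi(x))-f(z_B)=\int G_{f,B,x}\cdot\phi',\qquad G_{f,B,x}=\sum_{k\geq0}\pm\,t_{B_k}\,f^{[1]}(z_{B_k},z_{B_{k+1}}),
\end{equation}
with
\begin{equation}\label{eq:Gsize}
|G_{f,B,x}|_2\leq|B|^{1/2}\sum_{k\geq0}2^{-k/2}\,|f^{[1]}(z_{B_k},z_{B_{k+1}})| .
\end{equation}
The series defines a holomorphic polynomial in the field on \(B\), supported in \(B\) and linear in \(f\). The factor \(2^{-k/2}\) is what keeps ultraviolet divergences out of the estimates below.

We can now bound the mean over an interior cell \(I\). Let \(Y=(1+|\partial W(z_I)|^2)^{1/2}\). Averaging (\ref{eq:telescope}) over \(x\in I\), with \(f=\partial_iW\), and using \(F=\partial W(\phi)\) on \(I\), we see that \(\partial_iW(z_I)\) is exact. Expand \(f^{[1]}\) about \(z_I\) and use (\ref{eq:growth}). This shows that its size is at most \(CY^{1-\eta}\varrho\), where
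\begin{equation}
\varrho=\sum_{k\geq0}2^{-k/2}\int_I\big(1+|z_{B_k}-z_I|+|z_{B_{k+1}}-z_I|\big)^p\,dx .
\end{equation}
By (\ref{eq:increments}) we have \([z_{B_k}-z_I]_q\leq Ck\), so all moments of \(\varrho\) are bounded. Apply (\ref{eq:ward}) with \(\Phi=Y^{2q-2}\,\overline{\partial_iW(z_I)}\), for which \(|\Phi|+|\bar\partial\Phi|\leq CY^{2q-1}\), and sum over \(i\). The result is
\begin{equation}
[Y]_{2q}^{2q}\leq[Y]_{2q}^{2q-2}+C\,[Y^{2q-\eta}\varrho]_1\leq C\,[Y]_{2q}^{2q-\eta}.
\end{equation}
Thus all moments of \(Y\) are bounded, and by (\ref{eq:growth}) so are those of \(z_I\). For the first end cell the same conclusion follows from (\ref{eq:linear}), since \(z_{[0,1]}-\alpha=\int_0^1(1-x)\phi'\), and the last is treated likewise.

Means over longer dyadic intervals are averages of the \(z_I\), and means over shorter ones are controlled by (\ref{eq:increments}). Moreover each link contains a dyadic interval \(B\) with \(|B|\geq\epsilon/4\), and \(|\phi|\leq|z_B|+16|d_B|\) on that link. We conclude that
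\begin{equation}\label{eq:moments}
[z_B]_q\leq C\big(1+\log^+|B|^{-1}\big),\qquad[\phi(x)]_q\leq C\big(1+\log\epsilon^{-1}\big),
\end{equation}
and hence, from (\ref{eq:Gsize}), that
\begin{equation}\label{eq:Gmoments}
\big[\,|G_{f,B,x}|_2\big]_q\leq C\,|B|^{1/2}\qquad\text{for }|B|\geq1 .
\end{equation}
For \(f\) of given degree the last constant is proportional to the size of its coefficients. The same bound holds for the finite sum that represents \(f(z_I)-f(z_B)\), for a cell \(I\subset B\).

\subsection{Sharpening of the Bogomolny Bound}
\label{subsec:sharpening}

Consider now a sequence of regular supercharges with \(L\to\infty\), with arbitrary spacings, and with \((\alpha,\beta)\to(\alpha_\infty,\beta_\infty)\). Fix \(E\) and choose a unit vector \(\Psi\in\mathcal{V}\) for each member of the sequence.

We first select two widely separated scales on which the means of the field nearly agree. Let \(t\) be the largest integer with \(2^{t(t+1)}\leq L^{1/4}\). Let \(U\) be the union of the dyadic intervals of length \(2^{t(t+1)}\) in \([1,L-1]\), so that \(t\to\infty\) and \(|U|/L\to1\). On \(U\), let \(\phi_{(k)}\) be obtained by averaging \(\phi\) over dyadic intervals of length \(2^{kt}\). The differences \(\phi_{(k)}-\phi_{(k+1)}\), \(1\leq k\leq t\), are orthogonal in \(L^2(U)\). The sum of their squared norms is at most \(\int_U|\phi_{(1)}|^2\), whose expectation is at most \(C|U|\). For at least one \(k\) it follows that
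\begin{equation}\label{eq:pigeonhole}
\Av\,\langle|z_B-z_J|^2\rangle\leq C/t .
\end{equation}
Here \(\Av\) is the average over the \(|U|/\ell\) dyadic intervals \(B\subset U\) of length \(\ell=2^{kt}\), and \(J\) is the dyadic interval of length \(2^t\ell\) that contains \(B\).

Let \(f\) be a holomorphic polynomial, and let \(\chi\) be smooth and bounded with bounded derivatives. Let \(f_B\) be any average, with field independent weights, of the values \(f(\phi(x))\), \(x\in B\), or of the values \(f(z_I)\), \(I\subset B\). We claim that
\begin{equation}\label{eq:factorization}
\Av\,\big\langle\chi(z_J)\,\big(f_B-f(z_J)\big)\big\rangle\longrightarrow0 .
\end{equation}
Indeed, the functions \(f_B-f(z_B)\) are exact, with disjoint supports and with \([\Gamma_B]_2\leq C\ell^{1/2}\). Also \(|\bar\partial\chi(z_J)|\leq C(2^t\ell)^{-1/2}\). By (\ref{eq:ward}) their contribution to (\ref{eq:factorization}) is at most \(C(\ell\,|U|^{-1/2}+2^{-t/2})\), which tends to zero. That of \(f(z_B)-f(z_J)\) is at most \(Ct^{-1/2}\), by (\ref{eq:moments}) and (\ref{eq:pigeonhole}).

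The distributions of the \(z_J\), averaged over \(B\), have bounded moments of all orders. Along a subsequence they therefore converge, together with their moments, to a probability measure \(\mathfrak{m}\) on \(\mathbb{C}^n\). Take \(f=\partial_iW\) and \(f_B=\ell^{-1}\int_BF^i\). This \(f_B\) is itself exact, of size \(\ell^{-1/2}\), so that \(\Av\langle\chi(z_J)f_B\rangle\to0\). Hence \(\int\chi\,\partial_iW\,d\mathfrak{m}=0\) for every \(\chi\), and \textit{\(\mathfrak{m}\) is carried by the vacua}.

Next we cut the system in two across \(B\). Let \(\vartheta(x)\) vanish to the left of \(B\), equal \(\pi/2\) to its right, and be affine on it. Write \(Q=\sum_sQ_s\) as the sum of its site and link terms, and let \(\vartheta_s\) be the value of \(\vartheta\) at the site or at the midpoint of the link. Put \(Q^{(1)}=\sum\cos\vartheta_s\,Q_s\) and \(Q^{(2)}=\sum\sin\vartheta_s\,Q_s\). Distinct \(Q_s\) anticommute, site terms square to zero, and \(Q_e^2=\int_eF\cdot\phi'\). Regularity and summation by parts thus give
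\begin{equation}\label{eq:halves}
(Q^{(1)})^2=W_B-W(\alpha),\qquad(Q^{(2)})^2=W(\beta)-W_B ,
\end{equation}
where \(W_B\) is an average of the values of \(W(\phi)\) at the sites of \(B\). On the other hand
\begin{equation}
\sum_{i=1,2}\{Q^{(i)},Q^{(i)*}\}=H-\sum_{s,s'}\big(1-\cos(\vartheta_s-\vartheta_{s'})\big)\{Q_s,Q_{s'}^*\}.
\end{equation}
Only pairs consisting of a link of \(B\) and one of its endpoints contribute to the last sum. There are \(O(\ell/\epsilon)\) of these, each with a coefficient \(O(\epsilon^2/\ell^2)\). Each anticommutator is a matrix of norm at most \(C(\epsilon^{-1}+\max_e|\phi|^p)\), whose expectation is \(O(\epsilon^{-1})\) by (\ref{eq:moments}). Therefore the quantities \(h_i=\|Q^{(i)}\Psi\|^2+\|Q^{(i)*}\Psi\|^2\) satisfy
\begin{equation}\label{eq:cut}
h_1+h_2\leq\langle H\rangle+C/\ell .
\end{equation}

Let \(\chi_1,\chi_2\in C_c^\infty(\mathbb{C}^n)\) have modulus at most one. Commuting one factor \(Q^{(i)}\) through \(\chi_i(z_J)\), we find
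\begin{equation}\label{eq:localbound}
2\,\big|\big\langle\chi_i(z_J)\,(Q^{(i)})^2\big\rangle\big|\leq h_i+C\,|J|^{-1/2}h_i^{1/2}.
\end{equation}
Choose the \(\chi_i\) so that, at each of the finitely many vacua, \(\chi_1(W-W(\alpha_\infty))\) equals \(|W-W(\alpha_\infty)|\) and \(\chi_2(W(\beta_\infty)-W)\) equals \(|W(\beta_\infty)-W|\). Insert (\ref{eq:halves}) into (\ref{eq:localbound}), average over \(B\), and use (\ref{eq:factorization}) and (\ref{eq:cut}). Apply (\ref{eq:factorization}) once more, with \(\chi=1\), to the values \(W(z_I)\); the cells outside \(U\) are negligible by (\ref{eq:moments}). We have proved the following.

\begin{quote}
\textit{\textbf{Proposition.} Along a subsequence there is a probability measure \(\mathfrak{m}\) on the set of vacua such that}
\begin{gather}
\liminf\,\langle H\rangle\geq2\int\big(|W-W(\alpha_\infty)|+|W(\beta_\infty)-W|\big)\,d\mathfrak{m},\label{eq:sharp}\\
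\lim\Big\langle\frac1L\sum_IW(z_I)\Big\rangle=\int W\,d\mathfrak{m}.\label{eq:mean}
\end{gather}
\end{quote}
In particular, (\ref{eq:bound}) can be saturated in the limit only if the segment joining \(W(\alpha_\infty)\) to \(W(\beta_\infty)\) contains a critical value.

\section{Existence of the Quantum Soliton}
\label{sec:existence}

We now assume the hypotheses of part (ii). After multiplying \(W\) by a phase and adding a constant, we may suppose that \(W(b)=0\) and \(W(a)=M/2\). We decrease \(\rho>1\), if necessary, so that the convex hull of the two segments (\ref{eq:thimbles}) contains no critical value off the real axis. This does not change \(\nu\).

\subsection{Deformation of the Boundary Data}
\label{subsec:deformation}

Let \(\varphi\) denote the field of the model with boundary values \((a,b)\). We realize other boundary values on the same Hilbert space by setting
\begin{equation}
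\phi=\varphi+\xi,\qquad\xi(x)=(\alpha-a)(1-x)_++(\beta-b)(x-L+1)_+ .
\end{equation}
The obvious choice \(F=\partial W(\phi)\) is unsuitable, since \(|\partial W(\phi)-\partial W(\varphi)|_2\) is not bounded uniformly in \(\epsilon\). We retain \(\partial W(\varphi)\) and correct it by means of (\ref{eq:telescope}). For each end cell \(I\), with outer endpoint \(x_I\), the derivative \(\xi'\) is constant on \(I\), and we define
\begin{equation}
f_x(z)=-\xi'\cdot\partial W(z-\xi(x)),\qquad G_I=\int_I\big(G_{f_x,I,x}-G_{f_x,I,x_I}\big)\,dx .
\end{equation}
Then
\begin{equation}\label{eq:correction}
\int G_I\cdot\phi'=-\int_I\xi'\cdot\partial W(\varphi)\,dx-\int_I\frac{d}{dx}W\big(\phi(x_I)-\xi(x)\big)\,dx .
\end{equation}
The last integral equals \(W(\alpha)-W(a)\) for the first cell and \(W(b)-W(\beta)\) for the last. Since \(\phi'=\varphi'+\xi'\), it follows that
\begin{equation}\label{eq:dressed}
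F=\partial W(\varphi)+G_{[0,1]}+G_{[L-1,L]}
\end{equation}
defines a regular supercharge with boundary values \((\alpha,\beta)\).

Write \(D^{\alpha\beta}\) for the corresponding operator \(D\). By (\ref{eq:square}),
\begin{equation}\label{eq:physical}
(D^{ab})^2=H_{\epsilon,L}(a,b)-M .
\end{equation}
The difference \(D^{\alpha\beta}-D^{ab}\) is \(\theta^*(\xi')+\theta(G_{[0,1]}+G_{[L-1,L]})\) plus its adjoint, and the coefficients of \(f_x\) are \(O(|\xi'|)\). For unit vectors in the space \(\mathcal{V}\) of the deformed supercharge, (\ref{eq:Gmoments}) therefore gives
\begin{equation}\label{eq:lipschitz}
\|(D^{\alpha\beta}-D^{ab})\Psi\|\leq C\big(|\alpha-a|+|\beta-b|\big),
\end{equation}
with \(C\) independent of \(\epsilon\) and \(L\).

\subsection{Computation of the Index}
\label{subsec:index}

Let \((\alpha,\beta)=(a_u,b_v)\), with \(\omega=(u,v)\in\Delta\). By (\ref{eq:thimbles}), \(Z\) is real only when \(|u|=|v|\), and then \(Z=(|u|-1)M/2\). Thus \(Z\notin(-\infty,0]\) on \(\partial\Delta\). By (\ref{eq:square}) and (\ref{eq:bound}), \textit{every} admissible supercharge with such boundary values satisfies
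\begin{equation}\label{eq:gap}
D^2\geq2(|Z|+\re Z)\geq c>0\qquad\text{on }\partial\Delta ,
\end{equation}
where \(c\) depends only on the thimbles.

We recall the index of such a family, in the graph projection form used for example in \cite{ENN}. Let \(\gamma\) be the fermion parity and \(P_-=(1-\gamma)/2\). Let \(D_\omega\) be self-adjoint operators that anticommute with \(\gamma\), have compact and norm continuous resolvents, and are invertible on \(\partial\Delta\). Then
\begin{equation}
P_\omega=P_-+\big(\gamma+D_\omega/\operatorname{dist}(\omega,\partial\Delta)\big)^{-1}
\end{equation}
is a norm continuous family of projections, which differ from \(P_-\) by compact operators and tend to \(P_-\) at the boundary. The index is the class \([P]-[P_-]\in K^0(\Delta,\partial\Delta)\cong\mathbb{Z}\). It is additive and homotopy invariant. It vanishes if every \(D_\omega\) is invertible, as one sees by multiplying the family by a large constant. For Clifford multiplication on \(\Lambda\mathbb{C}^n\) by a map \(\sigma:\Delta\to\mathbb{C}^n\), it is the pullback of the Bott generator \cite{ABS}, and so equals \(\pm\) the degree of \(\sigma\) on \(\partial\Delta\).

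Condition (\ref{eq:admissible}) is affine in \(F\). We may therefore deform (\ref{eq:dressed}) linearly, through admissible supercharges, to the constant \(F=W^{[1]}(\alpha,\beta)\). By Sect.~\ref{subsec:supercharge} and (\ref{eq:gap}) the index is unchanged. It is also unchanged on passing to the coordinates (\ref{eq:modes}), since this is conjugation by translations that can be scaled continuously to zero. The family has now become
\begin{equation}
D_0+\hat\theta_0^*\cdot\sigma+\hat\theta_0\cdot\bar\sigma,\qquad\sigma=L^{-1/2}(\beta-\alpha)+L^{1/2}\,\overline{W^{[1]}(\alpha,\beta)} .
\end{equation}
The Clifford term anticommutes with \(D_0\). The family is thus invertible on the orthogonal complement of \(\ker D_0\), and on \(\ker D_0\cong\Lambda\mathbb{C}^n\) it is Clifford multiplication by \(\sigma\).

To find the degree of \(\sigma\), suppose that \(\beta-\alpha+s\,\overline{W^{[1]}}=0\) for some \(s\geq0\). Then \(Z=W^{[1]}\cdot(\beta-\alpha)=-s|W^{[1]}|^2\leq0\), which is impossible on \(\partial\Delta\). Hence \(\sigma\) has the same degree as \(b_v-a_u\), and \textit{the index of \(D^{\alpha\beta}\) is \(\pm\nu\), for every \(\epsilon\) and \(L\)}.

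This already gives, for every \(\epsilon>0\) and \(L\), boundary values on the thimbles at which (\ref{eq:bound}) is exactly saturated. To prescribe the position of the soliton as well, we let the phase of the supercharge depend on \(\mathsf{X}\).

Let \(\mathsf{Y}\) be defined like \(\mathsf{X}\), but with \(W(z)\) multiplied by \(\chi_0(L^{-1/(4p)}z)\), where the real function \(\chi_0\in C_c^\infty\) equals one on the unit ball. The truncated function has gradient \(O(L^{1/4})\), and the cells are disjoint, so \(|\bar\partial\mathsf{Y}|\leq CL^{-1/4}\). By (\ref{eq:moments}), the probability that \(\mathsf{Y}\neq\mathsf{X}\) tends to zero uniformly on \(\mathcal{V}\). Assume that \(\im w>0\); in the opposite case the sign of the exponent below is to be reversed. For small \(\kappa>0\) define
\begin{equation}\label{eq:tilted}
g=\tanh(\mathsf{Y}-r),\qquad\zeta=e^{-i\kappa g},\qquad\tilde D=\zeta Q+Q^*\bar\zeta ,
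\end{equation}
with \(Q\) the supercharge given by (\ref{eq:dressed}). Then
\begin{equation}\label{eq:relative}
\|(\tilde D-D^{\alpha\beta})\Psi\|\leq\sqrt2\,\kappa\,\big(\|D^{\alpha\beta}\Psi\|^2+2|Z|\,\|\Psi\|^2\big)^{1/2}+C\kappa L^{-1/4}\|\Psi\| .
\end{equation}

Fix \(\kappa<1/2\) so small, independently of \(\epsilon\) and \(L\), that (\ref{eq:gap}) and (\ref{eq:relative}) keep \(\tilde D\) invertible on \(\partial\Delta\). By the Kato-Rellich theorem \(\tilde D\) is self-adjoint, with compact resolvent, and depends continuously on \(\kappa\). The function \(\zeta\) does not involve \(\omega\), so the proof of continuity in \(\omega\) given in Sect.~\ref{subsec:supercharge} still applies. Letting \(\kappa\) decrease to zero, we see that this family too has index \(\pm\nu\neq0\). Hence \textit{\(\tilde D\) has a normalized zero mode \(\Psi_0\) at some point of \(\Delta\)}.

\subsection{Localization of the Zero Modes}
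\label{subsec:localization}

Take any sequence of lattices with \(L\to\infty\), and a zero mode \(\Psi_0\) for each. We first replace it by a vector to which the Proposition applies.

Let \(\tau=L^{-1/10}\). Choose \(O(1/\tau)\) smooth real functions on \([-1,1]\) whose squares sum to one, with supports of length at most \(\tau\) and derivatives \(O(1/\tau)\). For one of them, say \(\chi\), we have \(\|\chi(g)\Psi_0\|^2\geq\tau/C\). Let \(\Psi_1\) be the normalization of this vector. Commuting \(\tilde D\) with \(\chi(g)\) gives
\begin{equation}
\|\tilde D\Psi_1\|\leq CL^{-1/4}\tau^{-3/2}=C\tau .
\end{equation}
By (\ref{eq:relative}), \(Q\Psi_1\) and \(Q^*\Psi_1\) are bounded. Let \(g_0\) be a point in the support of \(\chi\), and let \(\zeta_0=e^{-i\kappa g_0}\). Since \(|\zeta-\zeta_0|\leq\tau\) on the support of \(\Psi_1\), we get \(\|D_{\zeta_0}\Psi_1\|\leq C\tau\).

Project \(\Psi_1\) onto the spectral subspace \(|D_{\zeta_0}|\leq\tau^{1/2}\) and normalize. This changes it by \(O(\tau^{1/2})\). By (\ref{eq:square}) the resulting vector \(\Psi\) lies in \(\mathcal{V}\), with \(E=1+2\max_\Delta|Z|\), and
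\begin{equation}\label{eq:quasimode}
\langle H\rangle+2\re(\zeta_0^2Z)\to0,\qquad\tanh(\mathsf{X}-r)-g_0\to0\quad\text{in probability}.
\end{equation}

Pass to a subsequence along which the Proposition holds and \(u,v,g_0\) converge, and denote the limits by the same letters. Then \(\lim\langle H\rangle\leq2|Z|\), whereas the right side of (\ref{eq:sharp}) is at least \(2|Z|\). Equality must hold throughout. Thus \(W\) takes its values \(\mathfrak{m}\)-almost surely on the segment from \(W(a_u)\) to \(W(b_v)\), and
\begin{equation}\label{eq:phase}
-Z=|Z|\,e^{2i\kappa g_0}.
\end{equation}

If \(u\neq0\) and \(v\neq0\), that segment misses the real axis and contains no critical value, which is impossible.

If \(u\neq0\) and \(v=0\), its only critical value is \(W(b)=0\), so \(\langle\mathsf{X}\rangle\to0\) by (\ref{eq:mean}). But \(-Z=W(a_u)\) has positive imaginary part, so (\ref{eq:phase}) gives \(g_0>0\). Hence \(\mathsf{X}>r\) with probability tending to one. As \([\mathsf{X}]_2\) is bounded, \(\liminf\langle\mathsf{X}\rangle\geq r>0\), a contradiction.

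If \(u=0\) and \(v\neq0\), the same reasoning gives \(\langle\mathsf{X}\rangle\to1\) and \(g_0<0\). Then \(\limsup\langle\mathsf{X}\rangle\leq r<1\), again a contradiction.

Therefore \(u=v=0\), and \(g_0=0\) by (\ref{eq:phase}). It now follows from (\ref{eq:quasimode}) that \(\|D^{\alpha\beta}\Psi\|\to0\) and that \(\mathsf{X}\to r\) in probability. Since \((\alpha,\beta)\to(a,b)\), equations (\ref{eq:physical}) and (\ref{eq:lipschitz}) yield
\begin{equation}
\big\langle H_{\epsilon,L}(a,b)-M\big\rangle=\|D^{ab}\Psi\|^2\longrightarrow0 .
\end{equation}
Projection onto the spectral subspace for \([M,M+\delta]\) thus changes \(\Psi\) by \(o(1)\). Every sequence of lattices with \(L\to\infty\) has a subsequence along which this conclusion holds. That is equivalent to part (ii) of the Theorem for \(\epsilon>0\).

To include \(\epsilon=0\), fix \(L\) and let the spacing tend to zero. By the norm resolvent convergence proved in the Appendix the eigenvalues converge, which gives (i). The limiting resolvent is compact, so the vectors just obtained, with \(\delta/2\) in place of \(\delta\), have a norm convergent subsequence. Its limit lies in the spectral subspace of \(H_{0,L}(a,b)\) for \([M,M+\delta]\). The means \(z_I\), and hence \(\mathsf{X}\), converge in the underlying Gaussian measure. This gives (ii).

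Finally, apply (ii) with \(k\) distinct values of \(r\). For small \(\delta\) the resulting vectors have inner products at most \(2\sqrt\delta\), and so are linearly independent. Thus \(M\leq E_k\leq M+\delta\) for all \(\epsilon\) once \(L\) is large, which is (iii).

\section{Explicit One-Component Examples}
\label{sec:examples}

Let \(n=1\), so that (\ref{eq:growth}) is automatic. Suppose that (\ref{eq:bps}) has a nonconstant solution joining \(a\) to \(b\). We verify that \(\nu\neq0\), whether or not these vacua are degenerate.

The orbit contains no critical point, and \(W\) maps it bijectively onto the open segment from \(W(a)\) to \(W(b)\). Choose \(w\) near the midpoint of this segment. A polynomial is a covering map away from its critical values, so the branch of \(W^{-1}\) defined by the orbit extends over the triangle, with limits \(a\) and \(b\) at the two vertices. It lifts the two other sides to arcs from \(a\) and from \(b\) that end at a common point of \(W^{-1}(w)\).

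Since \(a\) and \(b\) are critical, each side has a second lift issuing from the same vacuum. Prolonged slightly, the two lifts at each vacuum form a thimble. The thimbles cross transversally at the common point, and possibly once more at the ends of the second lifts. Both orientations are reversed at a second crossing, so its sign agrees with that of the first. Thus \(|\nu|\) is \(1\) or \(2\), and we obtain the following.

\begin{quote}
\textit{\textbf{Corollary.} Let \(W\) be any polynomial in one variable. If two distinct vacua are joined by a solution of (\ref{eq:bps}), then the quantum soliton mass equals the classical one, on every lattice and in the continuum.}
\end{quote}

For \(W=v^2z-z^3/3\), with \(v>0\), the kink \(v\tanh vx\) gives
\begin{equation}
M=\tfrac83\,v^3 .
\end{equation}
The loop expansion parameter is \(v^{-2}\). The formula persists for small \(v\), where the kink is much lighter than the classical meson, of mass \(2v\).

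For \(W=z-z^p/p\), with \(p\geq3\), the vacua are the \((p-1)\)-th roots of unity, and the critical values lie on the circle of radius \((p-1)/p\). The branch of \(W^{-1}\) that vanishes at the origin extends over the open disc. It carries the radius ending at \(W(a)\) to the radius ending at \(a\), and so lifts every chord between critical values to a soliton. The masses are
\begin{equation}
M_k=\frac{4(p-1)}{p}\,\sin\frac{\pi k}{p-1},\qquad k=1,\dots,p-2,
\end{equation}
in agreement with the spectrum proposed for these integrable models in \cite{FMVW}.

No such special structure is needed. For any real polynomial, two consecutive real critical points are joined by a real solution of (\ref{eq:bps}). For instance \(W=z^3/3-z^4/4\) has a soliton of mass \(1/6\) joining the degenerate vacuum \(z=0\) to the vacuum \(z=1\).

\section{Concluding Remarks}
\label{sec:concluding}

The physical case for the mass formula rests on the shortening of supermultiplets \cite{WO}, on the index of Cecotti, Fendley, Intriligator and Vafa \cite{CFIV}, and on the semi-classical identification of that index with an intersection number \cite{CV}. Our hypothesis \(\nu\neq0\) is the one these works predict. The vanishing of the one-loop correction was checked by Nastase, Stephanov, van Nieuwenhuizen and Rebhan \cite{NSNR}. Their paper also shows how sensitive such calculations are to boundary conditions and regularization. With minimal supersymmetry the central charge in fact acquires an anomaly \cite{SVV}.

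The closest rigorous work concerns the vacuum sector. Jaffe, Lesniewski and Weitsman \cite{JLW} constructed the one-component model on a circle and computed its index. Janowsky and Weitsman \cite{JW} analyzed its phases by a cluster expansion, and Ritter \cite{Ritter} studied its vacuum geometry where that expansion converges. Schlingemann \cite{Schlingemann} gave an algebraic construction of kink sectors. For the bosonic \(\phi^4_2\) model, Bellissard, Fr\"ohlich and Gidas \cite{BFG} related the soliton mass to the surface tension. These results do not determine a soliton mass exactly.

Several ingredients of our argument have antecedents. Hamiltonian lattice versions of the model go back to Elitzur and Schwimmer \cite{ES}. In the usual discretizations the central charge ceases to be central, because the Leibniz rule fails \cite{KLW}. Averaging \(\partial W\) over a link replaces it by a divided difference, which is the device by which Speight and Ward \cite{SW} preserve the classical Bogomolny bound. The link terms of (\ref{eq:Q}) are then the matrix factorizations that describe the identity defect \cite{BR}. Bogomolny bounds with Dirichlet data appear in Warner's work \cite{Warner}. The variable phase in (\ref{eq:tilted}) is akin to the binding of solitons by a slowly rotating phase in \cite{GMW}, although ours depends on the field and not on \(x\). The Appendix weighs logarithmic divergences against power law convergence, in the manner of Nelson \cite{Nelson}.

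We have defined the mass as a limit of ground state energies. We have not constructed the soliton representation on the whole line, and we have not shown that \(M\) lies on an isolated mass shell there. The latter would require a mass gap, which our proof does not use and which is not expected at a degenerate vacuum. Nor do we obtain the expected rate \(O(L^{-2})\) in (\ref{eq:main}), or decide what happens when \(\nu=0\).

\appendix
\section{Removal of the Ultraviolet Cutoff}
\label{sec:appendix}

Here \(W\) is any polynomial, \(L,\alpha,\beta\) are fixed, and constants may depend on them. We use the graded tensor product of \(\Lambda\mathbb{C}^n\) with the mode spaces of Sect.~\ref{subsec:free} for all \(k\geq1\), taken relative to the ground states of the \(\mathsf{N}_k\). This is the Fock space of the free massless theory. It consists of functions of the \(y_k\), square integrable for the product Gaussian measure, with values in a fermionic Fock space.

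A \textit{cutoff of size \(N\)} is one of two choices of \(s_k,c_k,\lambda_k\) for \(k<N\). The lattice cutoff is that of Sect.~\ref{subsec:free}. The momentum cutoff uses the exact sines and cosines, with \(\lambda_k=\pi k/L\). In both cases we put \(\lambda_k=\pi k/L\) for \(k\geq N\). We define \(\phi\) by (\ref{eq:modes}) and \(Q\) by (\ref{eq:Qmodes}), with \(F=\partial W(\phi)\) and with \(Q_0\) summed over all \(k\geq1\). The modes \(k\geq N\) decouple, and exciting them costs energy at least \(\pi N/L\).

In both cases \(Q^2=Z\), and the proofs of Sect.~\ref{subsec:supercharge} apply. The \(s_k\) and \(c_k\) are uniformly bounded and satisfy Bessel's inequality, and \(\lambda_k\) is comparable to \(k\). The quantities \(s_k\), \(c_k\) and \(\lambda_k/k\) differ from their continuum values by at most \(Ck/N\).

\subsection{Comparison of Two Cutoffs}

Consider two cutoffs, the second marked by a tilde, of large sizes \(N\) and \(\tilde N\) with ratio between \(1/2\) and \(2\). Let \(\mathcal{V}\) and \(\tilde{\mathcal{V}}\) be their spectral subspaces for \([0,E]\), with \(E\geq2\). We write \(A\lesssim B\) for \(A\leq C(E\log N)^CB\). Inequalities (\ref{eq:ward}) and (\ref{eq:linear}) hold on \(\mathcal{V}\) in the form
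\begin{equation}
X=\sum_k\lambda_k^{1/2}y_k\cdot G_k,\qquad\Gamma^2=\sum_k|G_k|^2,\qquad|\bar\partial\Phi|^2=\sum_k\lambda_k\Big|\frac{\partial\Phi}{\partial\bar y_k}\Big|^2 .
\end{equation}

Let \(X=\sum_{k\leq2N}\gamma_k\cdot y_k\) with \(|\gamma_k|\leq k^{-1/2}\). The part with \(2^j\leq k<2^{j+1}\) has \(\Gamma\leq C2^{-j/2}\) and \(|\bar\partial\bar X|\leq C2^{j/2}\). Summing (\ref{eq:linear}) over \(j\), we get
\begin{equation}\label{eq:logmoments}
[X]_q\lesssim1 .
\end{equation}
Thus \(\phi(x)\) and \(\tilde\phi(x)\), and with them \(|F|_2\) and \(|\tilde F|_2\), have moments \(\lesssim1\) on both \(\mathcal{V}\) and \(\tilde{\mathcal{V}}\). Let \(H_0=\sum k\mathsf{N}_k\), which is comparable to \(D_0^2\) and to \(\tilde D_0^2\). Since \(|D-D_0|\leq C(1+|F|_2)\), unit vectors \(\Psi\in\mathcal{V}\) satisfy
\begin{equation}\label{eq:crude}
\|H_0^{1/2}\Psi\|+\|(D-\tilde D)\Psi\|\lesssim1 ,
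\end{equation}
and the same is true of unit vectors \(\tilde\Psi\in\tilde{\mathcal{V}}\). We claim that
\begin{equation}\label{eq:form}
|\langle\tilde\Psi,(D-\tilde D)\Psi\rangle|\lesssim N^{-1/6}.
\end{equation}

The difference of the free parts commutes with \(H_0\). Since the \(\mathsf{N}_k\) are integer valued,
\begin{equation}
(D_0-\tilde D_0)^2=\sum_k(\lambda_k^{1/2}-\tilde\lambda_k^{1/2})^2\mathsf{N}_k\leq\frac CN\sum_kk^2\mathsf{N}_k\leq\frac CNH_0^2 .
\end{equation}
By (\ref{eq:crude}) it contributes \(\lesssim N^{-1/2}\) to (\ref{eq:form}).

Put \(K=\lfloor N^{1/3}\rfloor\). In the interaction terms with \(l>K\), write \(\hat\theta_l=(\mathsf{b}_l+\mathsf{d}_l^*)/\sqrt2\). Let each annihilation operator act on one of the two vectors and \(F_l\) or \(\tilde F_l\) on the other. Since \(\sum_{l>K}\mathsf{N}_l\leq H_0/K\), the Schwarz inequality shows that these terms contribute \(\lesssim K^{-1/2}\).

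For \(l\leq K\), let \(\phi^<\) be the field (\ref{eq:modes}) truncated to \(k\leq K^2\), and let \(f=\partial_iW\). Then
\begin{equation}
X:=\int c_l\,\big(f(\phi)-f(\phi^<)\big)=\sum_{K^2<k<N}\lambda_k^{-1/2}y_k\cdot\int s_k\,c_l\,f^{[1]}(\phi^<,\phi).
\end{equation}
By Bessel's inequality \(X\) is exact, of size at most \(CK^{-2}|f^{[1]}(\phi^<,\phi)|_2\), and \(|\bar\partial\bar X|\leq C(|\partial f(\phi)|_2+|\partial f(\phi^<)|_2)\). The Ward inequality with \(\Phi=\bar X\) gives \([X]_2^2\lesssim K^{-2}\). The same argument, still on \(\mathcal{V}\), applies to the second cutoff.

It remains to compare the truncated fields. The coefficient of \(y_k\) in \(\phi^<-\tilde\phi^<\) is at most \(CK^2N^{-1}k^{-1/2}\), and \(|c_l-\tilde c_l|\leq CK/N\). By (\ref{eq:logmoments}) we conclude that \([F_l-\tilde F_l]_2\lesssim K^{-1}\). The terms with \(l\leq K\) have pointwise norm at most \(2(\sum_{l\leq K}|F_l-\tilde F_l|^2)^{1/2}\), so they too contribute \(\lesssim K^{-1/2}\). This proves (\ref{eq:form}).

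\subsection{Convergence of the Resolvents}

Let \(R=(D-i)^{-1}\), let \(\Pi_E\) be the projection onto \(\mathcal{V}\), and take \(E'\geq E\geq2+4|Z|\). On \(\mathcal{V}\) we have \(\tilde R-R=\tilde R(D-\tilde D)R\). Insert \(\tilde\Pi_{E'}\) and its complement after \(\tilde R\). Using (\ref{eq:form}) for the first part and (\ref{eq:crude}) for the second, we obtain
\begin{equation}
\|(\tilde R-R)\Pi_E\|\leq C(E'\log N)^CN^{-1/6}+CE'^{-1/2}(E\log N)^C .
\end{equation}
Exchanging the two cutoffs and the sign of \(i\) gives the same bound for \(\tilde\Pi_E(\tilde R-R)\). The remaining part, \((1-\tilde\Pi_E)(\tilde R-R)(1-\Pi_E)\), is \(O(E^{-1/2})\). Choose \(E'\) to be a small power of \(N\), and then \(E\) a small power of \(E'\). The result is \(\|\tilde R-R\|\leq CN^{-\delta_0}\) for some \(\delta_0>0\). Summing over successive doublings of \(N\), we find that the resolvents for both kinds of cutoff converge to one compact operator \(R_\infty\), with
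\begin{equation}\label{eq:rate}
\|R-R_\infty\|\leq CN^{-\delta_0}.
\end{equation}

This limit is injective. Suppose that \(R_\infty\Xi=0\), and let \(\Omega\) be a joint eigenvector of the \(\mathsf{N}_k\). The Gaussian variance of \(\phi(x)\) is \(O(\log N)\), so \(\|D\Omega\|\leq C_\Omega(\log N)^C\). By (\ref{eq:rate}),
\begin{equation}
\langle\Omega,\Xi\rangle=\langle(D+i)\Omega,R\,\Xi\rangle\longrightarrow0 .
\end{equation}
Such \(\Omega\) span a dense subspace, so \(\Xi=0\).

The identities \(R-R^*=2iRR^*=2iR^*R\) pass to the limit. An injective operator that satisfies them is the resolvent \((D_\infty-i)^{-1}\) of a self-adjoint operator. We define
\begin{equation}
H_{0,L}(\alpha,\beta):=D_\infty^2-2\re Z .
\end{equation}
It has compact resolvent, and it is the norm resolvent limit of both the lattice and the momentum cutoff Hamiltonians.

\end{document}
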